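\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}

\title{Nowhere regular solutions for fully nonlinear uniformly elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}

\def\R{\mathbb{R}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\eps{\varepsilon}
\def\lmax{\lambda_{\max}}
\def\tr{{\rm tr}\,}
\def\Tr{{\rm Tr}}
\def\fin{\hfill$\square$\medskip}

\begin{document}
\maketitle

\section{Introduction}

We prove here that a solution of a uniformly elliptic equation $F(D^2u)=0$ may be singular at every point of its domain. For any $\eps>0$ we construct an Isaacs operator in $\R^{26}$ and a solution in the unit ball, with polynomial boundary values, which is not of class $C^{1,\eps}$ in any open set. The main tool is a perturbation that carries the Hessian over a long distance inside an arbitrarily small ball, at no cost in ellipticity.

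Birindelli and Demengel \cite{BD} proved Harnack's inequality in the plane for operators modelled on $|\nabla u|^\alpha F(D^2u)$, where $\alpha>-1$ and $F$ is uniformly elliptic and positively homogeneous. Combining it with the results of D\'avila, Felmer and Quaas \cite{DFQ}, they obtained H\"older continuous eigenfunctions in unbounded domains. This theory asks neither convexity nor smoothness of $F$. The same is true of the $C^{1,\beta}$ estimate that follows from the Krylov--Safonov theorem, see \cite{CC}, and of its extension to degenerate equations \cite{IS}. The question we address is whether solutions of equations in this class are any better than $C^{1,\beta}$, at least somewhere.

They are $C^{2,\beta}$ when $N=2$ (Nirenberg) and when $F$ is convex (Evans and Krylov). In general they are not: Nadirashvili and Vl\u{a}du\c{t} \cite{NV1,NV2}, in part with Tkachev \cite{NTV}, found homogeneous solutions with an isolated singularity, in dimension as low as five. One could still expect the singularities to be confined to a small set. Indeed every solution is twice differentiable almost everywhere \cite{Tr}, and Armstrong, Silvestre and Smart \cite{ASS}, building on the work of Savin \cite{Sa}, proved the following.

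\medskip
{\it If $F$ is uniformly elliptic and $DF$ is uniformly continuous, every viscosity solution of $F(D^2u)=0$ is $C^{2,\beta}$ outside a closed set of Hausdorff dimension strictly less than $N$.}
\medskip

The smoothness assumption excludes every nonlinear homogeneous operator, and they asked whether partial regularity holds for Isaacs equations. Guti\'errez and Huang \cite{GH} have recently obtained it for some classes of nondifferentiable operators. In the other direction, Chu \cite{Chu1} has shown that the dimension bound fails for general $F$: in $\R^5$, any compact nowhere dense subset of the unit ball is, up to a countable set, the singular set of a $C^{1,1}$ solution. These solutions have bounded Hessian and are still regular on a dense open set.

We show that no partial regularity survives. The regular set can be empty, and for Isaacs equations the $C^{1,\beta}$ theory cannot be improved in any open subset of the domain. For elliptic systems, solutions with an empty regular set go back to M\"uller and \v{S}ver\'ak \cite{MS}. To our knowledge none was known for a scalar uniformly elliptic equation.

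As in \cite{NV1}, we build the function first: it solves some uniformly elliptic equation as soon as all the differences of its Hessians are uniformly indefinite. Planting one small copy of a singular solution is easy. The difficulty is that new copies must be planted on top of the old ones, where the Hessian is already huge, and the ellipticity must not deteriorate. We therefore split the variables. Five of them carry the singular solutions. The Hessian in the others stays bounded, determines the position and absorbs all the errors. Before planting a new copy we bring the large $5\times5$ block back to the origin, using a function whose degree of homogeneity drifts slowly from $3$ to almost $2$ and back. This function is made from a Cartan cubic; such cubics were used to produce singular solutions in \cite{NTV}, and in the setting of Jordan algebras in \cite{Chu2}. We conclude with Baire's theorem, a device familiar from differential inclusions \cite{Ki}.

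\section{Assumptions on $F$}

We denote by $S$ the space of symmetric $N\times N$ matrices, by $|M|$ the operator norm, by $\lmax(M)$ the largest eigenvalue, and by $B$ the open unit ball. Two conditions on $F:S\to\R$ will appear.

\begin{itemize}
\item[(H1)] $F(sM)=sF(M)$ for all $s\geq0$ and $M\in S$.
\item[(H2)] There are constants $0<a\leq A$ such that, for $M,X\in S$ with $X\geq0$,
$$a\,\tr X\leq F(M+X)-F(M)\leq A\,\tr X.$$
\end{itemize}

The operators satisfying both are the Isaacs operators
$$F(M)=\inf_i\sup_j\tr(A_{ij}M),\qquad aI\leq A_{ij}\leq AI.$$
An example is Pucci's operator $\cM^+_{a,A}(M)=A\,\tr M^+-a\,\tr M^-$. If $F$ satisfies (H1) and (H2), then $|p|^\alpha F(M)$ satisfies the hypotheses of \cite{BD} for every $\alpha>-1$.

Solutions are understood in the viscosity sense \cite{CC}. The {\it singular set} of a solution is the set of points having no neighbourhood in which it is $C^2$.

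\section{Main results}

\subsection{Unbounded Hessian in every ball.}

\begin{theo}\label{th1}
Let $N\geq26$ and $\eps\in(0,1)$. There exist an operator $F$ satisfying (H1) and (H2) and a solution $u\in C^1(\overline B)$ of
$$F(D^2u)=0\quad\mbox{in }B$$
such that, for every ball $B'\subset B$,
$$u\notin C^{1,\eps}(B')\qquad\mbox{and}\qquad u\notin W^{2,5+\eps}(B').$$
When $N=26$, the boundary values of $u$ are those of a cubic polynomial.
\end{theo}

The solution of the Dirichlet problem is unique, so there is no better solution with the same data. The ratio $A/a$ has to depend on $\eps$, because of the $C^{1,\beta}$ estimate.

\begin{rema}
By \cite{Tr} the function $u$ is twice differentiable almost everywhere. These points nevertheless form a meagre set. Indeed, for each $j$, the set of $x\in B$ such that
$$|u(y)-u(x)-\nabla u(x)\cdot(y-x)|\leq j|y-x|^{1+\eps}\quad\mbox{for all }y\in B$$
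is closed in $B$, and by Theorem \ref{th1} it has empty interior.
\end{rema}

Adding a suitable affine function to $u$ gives at once the following.

\begin{cor}
For $N$, $\eps$ and $F$ as in Theorem \ref{th1} and every $\alpha>-1$, the equation $|\nabla u|^\alpha F(D^2u)=0$ has a positive solution in $B$, without critical points, which is $C^{1,\eps}$ in no ball.
\end{cor}

\subsection{Bounded Hessian.}

A bound on the Hessian does not restore partial regularity, and for this statement fewer dimensions are needed.

\begin{theo}\label{th2}
Let $N\geq8$. There exist an operator $F$ satisfying (H2) and a solution $u\in C^{1,1}(\overline B)$ of $F(D^2u)=0$ whose singular set is the whole of $B$. If $N\geq10$, one can choose $F$ to satisfy (H1) as well.
\end{theo}

We do not claim that these dimensions are optimal. Our proof says nothing about $3\leq N\leq7$.

\section{Known results.}

The singularity that we plant is that of Nadirashvili and Vl\u{a}du\c{t}. It is used only for Theorem \ref{th1}.

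\begin{theo}[\cite{NV2}]\label{thNV}
For every $\delta\in(0,1)$ there is a nonzero function $U$ on $\R^5$, homogeneous of degree $2-\delta$ and smooth outside the origin, which solves an equation $F_0(D^2U)=0$ in the unit ball, with $F_0$ satisfying (H2).
\end{theo}

Consider the cone $\cC=\{sD^2U(x):\ s\geq0,\ x\neq0\}$. By homogeneity, any two nonzero elements of $\cC$ become values of $D^2U$ in the unit ball after multiplication by a common large factor. Hence (H2) gives a constant $C_0$ such that
\begin{equation}\label{cone}
|K-\tilde K|\leq C_0\,\lmax(K-\tilde K)\qquad\mbox{for all }K,\tilde K\in\cC,
\end{equation}
the case of a zero element following by continuity.

We also use the stability of viscosity solutions \cite[Proposition 2.9]{CC}, together with Ascoli's theorem.

\begin{prop}\label{stab}
Let $F_n$ satisfy (H2) with the same constants and with $F_n(0)$ bounded. If $F_n(D^2u_n)=0$ and $u_n\to u$ locally uniformly, then a subsequence of $F_n$ converges locally uniformly to an operator $F$, and $F(D^2u)=0$.
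\end{prop}

Finally, let $V$ be the space of $3\times3$ Hermitian matrices over the complex numbers ($m=2$) or the octonions ($m=8$). It carries the product $x\circ y=\frac12(xy+yx)$, the unit $\mathbf 1$, the trace $\Tr$ and the scalar product $\langle x,y\rangle=\Tr(x\circ y)$. The following facts are in \cite[Chapters III--V]{FK}.

\begin{prop}\label{jordan}
The trilinear form $\langle x\circ y,z\rangle$ is symmetric, and the scalar product of two squares is nonnegative. Every $e\in V$ can be written
$$e=e_1c_1+e_2c_2+e_3c_3,\qquad e_1\geq e_2\geq e_3,$$
where the $c_i$ are orthonormal, $c_i\circ c_j=\delta_{ij}c_i$ and $c_1+c_2+c_3=\mathbf 1$. The space
$$V_{12}=\{v:\ c_1\circ v=c_2\circ v=\tfrac12v,\ c_3\circ v=0\}$$
has dimension $m$ and is orthogonal to $c_1,c_2,c_3$.
\end{prop}

\section{Proofs of the main results}

\subsection{Proof of existence}

We identify the traceless elements of $V$ with $\R^N$, $N=3m+2$, through an orthonormal basis, and we set
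$$P(x)=\Tr(x^3),\qquad T[e]=D^2P(e).$$
The two theorems are treated together.

\medskip
\noindent{\bf Case I} (Theorem \ref{th1}). Here $m=8$ and $N=26$. We write $x=(x',x'')\in\R^5\times\R^{21}$ and put $L=\{x_1=\dots=x_6=0\}$. We fix $\delta\in(0,1)$ with $1-\delta<\eps$ and $\delta(5+\eps)\geq5$, and take $U$ and $\cC$ from Section 4. The elements of $\cC$ are regarded as $N\times N$ matrices supported in the $x'x'$ block.

\medskip
\noindent{\bf Case II} (Theorem \ref{th2}). Here $m=2$ and $N=8$. There are no variables $x'$, so that $x''=x$, and we put $L=\R^8$ and $\cC=\{0\}$.

\medskip
In both cases $L$ has codimension $m-2$ and lies in $\{x'=0\}$. For $M\in S$, let $M'$ and $M''$ be its two diagonal blocks, and define
$$\|M\|=|M'|+|M''|,\qquad G(M)=\max_{v\in L,\ |v|=1}\langle Mv,v\rangle-\theta\|M\|.$$
The constant $\theta\in(0,1)$ depends only on $m$ and is fixed in Lemma \ref{model}. The seminorm $\|\cdot\|$ ignores the off-diagonal block. The function $G$ is positively homogeneous, and
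\begin{equation}\label{lipG}
|G(M)-G(\tilde M)|\leq2\|M-\tilde M\|.
\end{equation}

\begin{defi}\label{adm}
A pair $(u,K)$ is admissible if there is a finite union $\Sigma$ of affine subspaces of codimension at least two such that:
\begin{itemize}
\item[(i)] $u\in C^1(\overline B)$; both $u$ and $K:B\setminus\Sigma\to\cC$ are smooth in $B\setminus\Sigma$; and $u=P$, $K=0$ near $\partial B$;
\item[(ii)] the map $H=D^2u-K$ satisfies $\sup_{B\setminus\Sigma}\|H-D^2P\|<1$;
\item[(iii)] for some $c>0$,
$$G(H(x)-H(y))\geq c|x-y|\qquad\mbox{for all }x,y\in B\setminus\Sigma.$$
\end{itemize}
\end{defi}

The constant $c$ may depend on the pair, whereas $\theta$ does not. The following result is proved in the next two subsections.

\begin{prop}\label{dense}
The pair $(P,0)$ is admissible. For every admissible pair $(u,K)$ and every ball $B'\subset B$ there are admissible pairs $(u_n,K_n)$ such that:
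\begin{itemize}
\item[] in Case I, $u_n\to u$ in $C^1(\overline B)$ and $u_n\notin C^{1,\eps}(B')\cup W^{2,5+\eps}(B')$;
\item[] in Case II, $u_n\to u$ in $W^{2,\infty}(B)$ and $u_n\notin C^2(B')$.
\end{itemize}
\end{prop}

We first check that admissible functions solve equations with a common ellipticity.

\begin{lemme}\label{operator}
There are constants $A$ and $\kappa$ such that, for every admissible pair $(u,K)$, each of the functions $w$ below solves an equation $F(D^2w)=0$, where $F$ satisfies (H2) with constants $1$ and $A$:
\begin{itemize}
\item[(a)] in Case I, $w=u+\kappa x_6x_7$ in $B$;
\item[(b)] in Case II, $w=u$ in $B$;
\item[(c)] in Case II, $w=u+x_9x_{10}$ in $B\times\R^2$.
\end{itemize}
In (a) and (c), $F$ also satisfies (H1). In (b), $|F(0)|$ is bounded independently of $u$.
\end{lemme}

\noindent{\em Proof.} Let $\Gamma$ be the set of values of $D^2w$ outside $\Sigma$ in (b), and the cone of their nonnegative multiples in (a) and (c). We claim that
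\begin{equation}\label{ell}
|M-\tilde M|\leq C\,\lmax(M-\tilde M)\qquad\mbox{for all }M,\tilde M\in\Gamma,
\end{equation}
with $C$ independent of the pair. In (b) this follows from (iii), with $C=1/\theta$.

In (a) and (c), by scaling and continuity, it is enough to estimate
$$X=D^2w(x)-sD^2w(y),\qquad s\geq0,$$
in terms of $\tau=\max(\lmax(X),0)$. Put $\Delta=H(x)-H(y)$. By (ii), $\|H\|\leq C_1$ with $C_1$ depending only on $m$.

In (a), with $Q=D^2(x_6x_7)$,
$$X=\big(K(x)-sK(y)\big)+\Delta+(1-s)\big(H(y)+\kappa Q\big).$$
The first term and $Q$ vanish as quadratic forms on $L$. Restricting $X$ to $L$ and using $G(\Delta)\geq0$, we get
\begin{equation}\label{Delta}
\theta\|\Delta\|\leq\tau+C_1|1-s|.
\end{equation}
Since $Q$ has the eigenvalues $\pm1$, the block $X''$ gives
$$\kappa|1-s|\leq\tau+\|\Delta\|+C_1|1-s|.$$
We choose $\kappa=1+C_1+C_1/\theta$. Then $|1-s|+\|\Delta\|\leq C\tau$, and so $|X''|\leq C\tau$. The block $X'$ now gives $\lmax(K(x)-sK(y))\leq C\tau$, whence $|X'|\leq C\tau$ by (\ref{cone}). The matrix $\tau I-X$ is nonnegative and its diagonal blocks are $O(\tau)$. Therefore $|X|\leq C\tau$.

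In (c), the block of the last two variables gives $|1-s|\leq\tau$. Together with (\ref{Delta}), which still holds, this gives $|X|\leq C\tau$. The claim is proved.

Let $A$ be $C$ times the dimension. By (\ref{ell}), $\cM^+_{1,A}(M-\tilde M)\geq0$ for $M,\tilde M\in\Gamma$. Hence
$$F(M)=\inf_{\tilde M\in\Gamma}\cM^+_{1,A}(M-\tilde M)$$
vanishes on $\Gamma$, is finite, and satisfies (H2). It satisfies (H1) when $\Gamma$ is a cone. In (b) it vanishes at $D^2P(x)$ for $x$ near $\partial B$, which bounds $F(0)$.

Thus $w$ is a classical solution outside finitely many hyperplanes $\{\ell_j=0\}$. Suppose that $\varphi$ is $C^2$ and that $w-\varphi$ has a strict local minimum at $x_0$. For small $\sigma>0$, the function $w-\varphi-\sigma\sum_j|\ell_j|$ has a local minimum at a point $x_\sigma$, with $x_\sigma\to x_0$. As $w$ is $C^1$, this point lies on none of the hyperplanes. So $D^2\varphi(x_\sigma)\leq D^2w(x_\sigma)$, and in the limit $F(D^2\varphi(x_0))\leq0$. Maxima are treated in the same way.
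\fin

\noindent{\em Proof of Theorem \ref{th1}.} Let $\mathcal X$ be the closure in $C^1(\overline B)$ of the set of functions $u$ belonging to an admissible pair in Case I. It is a nonempty complete metric space. For a ball $B'\subset B$ with rational centre and radius and for an integer $j$, consider the set of $u\in\mathcal X$ such that
$$[\nabla u]_{C^{0,\eps}(B')}\leq j\qquad\mbox{or}\qquad\|D^2u\|_{L^{5+\eps}(B')}\leq j.$$
This set is closed, and by Proposition \ref{dense} it has empty interior. By Baire's theorem, some $u\in\mathcal X$ lies in none of these countably many sets.

By Lemma \ref{operator}(a) and Proposition \ref{stab}, the function $u+\kappa x_6x_7$ solves an equation whose operator satisfies (H1) and (H2). It equals $P+\kappa x_6x_7$ on $\partial B$. This proves the theorem for $N=26$. For $N>26$, take the same function, independent of the new variables, and add to $F$ the Laplacian in those variables.
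\fin

\noindent{\em Proof of Theorem \ref{th2}.} In Case II, admissible functions belong to $W^{2,\infty}(B)$ by (i) and (ii). Let $\mathcal X$ be their closure in this space. For each rational ball $B'$, the set $\mathcal X\cap C^2(B')$ is closed, and it has empty interior by Proposition \ref{dense}. So some $u\in\mathcal X$ is $C^2$ in no ball. Parts (b) and (c) of Lemma \ref{operator}, with Proposition \ref{stab}, give the statements for $N=8$ and $N=10$. The other dimensions follow as before.
\fin

\subsection{A model perturbation of the cubic.}

Set $p(y)=P(y)/|y|^2$ and $p(0)=0$. This function is Lipschitz and homogeneous of degree one.

\begin{lemme}\label{cubic}
For every $e\in\R^N\setminus\{0\}$ there are a number $\nu\geq|e|$ and a subspace $W\subset\R^N$ of dimension $m+1$ such that
$$\langle T[e]v,v\rangle=\nu|v|^2\quad\mbox{for }v\in W,\qquad p(y+e)-p(y)\leq\frac\nu2\quad\mbox{for }y\in\R^N.$$
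\end{lemme}

\noindent{\em Proof.} Decompose $e$ as in Proposition \ref{jordan} and put $\nu=-3e_3$. Since $e_1+e_2+e_3=0$, we have $|e|^2\leq6e_3^2$, so $\nu\geq|e|$. Let $W=V_{12}\oplus\R(c_1-c_2)$; its elements are traceless. The bilinear form of $T[e]$ is $6\langle e\circ v,w\rangle$. For $v\in V_{12}$ we have $e\circ v=-\frac12e_3v$. For $v=c_1-c_2$ we have $\langle e\circ v,v\rangle=e_1+e_2=-\frac12e_3|v|^2$. This proves the first assertion.

Let $x$ be traceless with $|x|=1$. Its eigenvalues are the roots of $\lambda^3-\frac12\lambda-\frac13P(x)$, so that $x^4=\frac12x^2+\frac13P(x)x$. Hence
$$\Pi:=(2x^2-\mathbf 1)^2=\mathbf 1-2x^2+\tfrac43P(x)x,\qquad\Tr\,\Pi=1.$$
Both $\Pi$ and $e-e_3\mathbf 1$ are squares, and so $\langle\Pi,e\rangle\geq e_3$. Consequently
$$\partial_ep(x)=3\langle x^2,e\rangle-2P(x)\langle x,e\rangle=-\tfrac32\langle\Pi,e\rangle\leq\frac\nu2.$$
By homogeneity this holds at every $x\neq0$, and we integrate along the segment from $y$ to $y+e$.
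\fin

The next lemma is the heart of the construction. In part (a) the Hessian is displaced by an arbitrary matrix $Z_0$, and the constants do not depend on $Z_0$.

\begin{lemme}\label{model}
There are positive constants $\theta$, $c_1$, $C_2$, depending only on $m$, with the following properties.
\begin{itemize}
\item[(a)] For every $Z_0\in S$ there are smooth functions $\Phi:\R^N\to\R$ and $\zeta:\R^N\to[0,1]$ such that
$$\Phi=P\ \mbox{ and }\ \zeta=0\ \mbox{ outside }B,\qquad\zeta=1\ \mbox{ near }0,$$
$$|x||\nabla\zeta|\leq1\ \mbox{ and }\ |\nabla\Phi|\leq C_2(1+|Z_0|)\ \mbox{ in }B,$$
and such that $R=D^2\Phi-\zeta Z_0$ satisfies $|R|\leq C_2$ in $B$ and
\begin{equation}\label{Rell}
G(R(x)-R(\tilde x))\geq c_1|x-\tilde x|\qquad\mbox{for all }x,\tilde x.
\end{equation}
\item[(b)] There is $\Phi\in C^1(\R^N)$, smooth outside the origin, equal to $P$ outside $B$ and not twice differentiable at the origin, such that $R=D^2\Phi$ satisfies $|R|\leq C_2$ in $B\setminus\{0\}$, and (\ref{Rell}) for $x,\tilde x\neq0$.
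\end{itemize}
\end{lemme}

\noindent{\em Proof.} Let $\eta\in(0,\frac12)$, to be fixed below, and let $t_0\in[4,\infty]$. Choose a smooth function $\omega\geq0$ on $\R$ with
$$\omega=0\ \mbox{ on }(-\infty,0],\qquad|\omega'|,|\omega''|\leq1,\qquad\omega(t)\geq\frac t2-1\ \mbox{ for }0\leq t<t_0.$$
If $t_0$ is finite, we also require $\omega$ to be nonincreasing on $[t_0,\infty)$ and compactly supported; a mollified tent function will do. Define
$$b=e^{-\eta\omega},\qquad\mu(t)=\exp\Big(-\int_0^tb\Big),\qquad h(t)=\eta\int_0^t(1-b)\mu.$$
Write $x=r\xi$ with $|\xi|=1$, and $t=-\log r$. For $Z\in S$ with $|Z|\leq1$, set
$$\Phi(x)=r^2\mu(t)P(\xi)+\tfrac12h(t)\langle Zx,x\rangle,\qquad R=D^2\Phi-h(t)Z,\qquad y=\mu(t)\xi.$$
For $r\geq1$ we have $\mu=r$ and $h=0$, so $\Phi=P$. In general the first term behaves locally like a homogeneous function of degree $2+b$.

\medskip
{\em Step 1: the form of $R$.} Since $\mu'=-b\mu$ and $h'=\eta(1-b)\mu$, differentiation gives
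$$R(x)=\mu(t)\,\Xi(\xi,z(t)),\qquad z=(b,b')\in[-1,1]^2,$$
where $\Xi$ is a polynomial in $\xi$, $z$, $\eta$ and $Z$. In particular $|R|\leq C$ in $B$. In Steps 1 and 2, constants $C$ depend only on $m$. Put $\Psi(y,z)=|y|\,\Xi(y/|y|,z)$. Then $R(x)=\Psi(y,z(t))$, and
\begin{equation}\label{Psi}
|\Psi(y,z)-\Psi(\tilde y,z)|\leq C|y-\tilde y|,\qquad|\Psi(y,z)-\Psi(y,\tilde z)|\leq C|y||z-\tilde z|.
\end{equation}

If $f=f(r)$ is radial and $v$ is a unit vector orthogonal to $x$, then $\partial_{vv}(fg)=f\,\partial_{vv}g+r^{-1}f'g$. We apply this to $(\mu/r)P(x)$ and to $\frac12h\langle Zx,x\rangle$. For each value $z=(b,b')$ of $z(t)$, each $y\neq0$ and each unit vector $v\perp y$, we obtain
\begin{equation}\label{tang}
\langle\Psi(y,z)v,v\rangle=\langle T[y]v,v\rangle-(1-b)\,p(y)-\frac\eta2(1-b)\frac{\langle Zy,y\rangle}{|y|}.
\end{equation}

\medskip
{\em Step 2: two points.} Let $x\neq\tilde x$ be nonzero, and mark with a tilde the quantities attached to $\tilde x$. We have $|z'|\leq3\eta b=3\eta|\mu'|/\mu$, and $\mu$ is strictly monotone. Hence $y\neq\tilde y$ and
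$$\min(\mu,\tilde\mu)\,|z-\tilde z|\leq3\eta|\mu-\tilde\mu|\leq3\eta|y-\tilde y|.$$
Let $z_*$ be the value of $z$ at the point where $\mu$ is larger. By (\ref{Psi}),
$$R(x)-R(\tilde x)=\Psi(y,z_*)-\Psi(\tilde y,z_*)+O(\eta|y-\tilde y|),$$
and in particular $\|R(x)-R(\tilde x)\|\leq C|y-\tilde y|$.

Apply Lemma \ref{cubic} with $e=y-\tilde y$. Since $\dim W=m+1$ and $L$ has codimension $m-2$, there is a unit vector $v\in W\cap L$ orthogonal to both $y$ and $\tilde y$. By (\ref{tang}), and because $0\leq1-b\leq1$,
$$\langle(R(x)-R(\tilde x))v,v\rangle\geq\nu-\frac\nu2-C\eta|e|\geq\Big(\frac12-C\eta\Big)|y-\tilde y|.$$
We now fix $\eta$ and $\theta$ so small, depending only on $m$, that
\begin{equation}\label{Gy}
G(R(x)-R(\tilde x))\geq\tfrac14|y-\tilde y|.
\end{equation}

\medskip
{\em Step 3: from $y$ to $x$.} The integral $\int_0^{t_0}b$ is bounded independently of $t_0$. Hence $\mu\geq c_0$ on $[0,t_0)$, with $c_0\in(0,1)$ depending only on $\eta$.

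As a function of $r$, $\mu$ has derivative $b\mu e^t$. This equals $1$ for $t\leq0$. It is at least $c_0$ on $[0,t_0)$, since $\omega(t)\leq t$. It is nondecreasing for $t\geq t_0$, where its logarithmic derivative is $1-b-\eta\omega'\geq0$. So $|\mu-\tilde\mu|\geq c_0|r-\tilde r|$. Moreover $\mu\geq r$, because $b\leq1$. Therefore
$$|y-\tilde y|^2=(\mu-\tilde\mu)^2+\mu\tilde\mu|\xi-\tilde\xi|^2\geq c_0^2|x-\tilde x|^2,$$
and (\ref{Gy}) gives (\ref{Rell}) with $c_1=c_0/4$, for $x,\tilde x\neq0$.

\medskip
{\em Step 4: conclusion.} If $t_0$ is finite, then $b=1$ for large $t$. Near the origin $\mu/r$ is constant and $h$ equals a constant $h_\infty$. So $\Phi$ is a polynomial there, and (\ref{Rell}) extends to the origin. Furthermore
$$h_\infty\geq\eta c_0\int_0^{t_0}(1-b)\longrightarrow\infty\qquad\mbox{as }t_0\to\infty.$$
For (a), choose $t_0$ such that $h_\infty\geq\max(1,|Z_0|)$, and take $Z=Z_0/h_\infty$ and $\zeta=h/h_\infty$. The bounds on $\nabla\zeta$ and $\nabla\Phi$ follow from $0\leq h'\leq1$ and $\mu\leq1$ in $B$.

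For (b), take $t_0=\infty$ and $Z=0$. Then $\Phi$ is odd, $\nabla\Phi(0)=0$, and $\mu\geq c_0$ shows that $\Phi$ is not $o(|x|^2)$. So $\Phi$ is not twice differentiable at the origin.
\fin

\subsection{Proof of Proposition \ref{dense}.}

Using (\ref{Rell}) outside $B$, where $R=D^2P$, we find
\begin{equation}\label{Tell}
G(T[e])\geq c_1|e|\qquad\mbox{for all }e.
\end{equation}
Hence $(P,0)$ is admissible.

From now on $(u,K)$ is an admissible pair and $x_0\in B'\setminus\Sigma$. All the modifications take place in small balls around $x_0$ that are compactly contained in $B'\setminus\Sigma$. Sizes and Lipschitz constants of matrix-valued maps are measured with $\|\cdot\|$. The following lemma reduces admissibility to a local question.

\begin{lemme}\label{local}
Let $\cL=DH(x_0)$, a linear map from $\R^N$ to $S$. Let $W_r$ be maps with values in $S$, defined except possibly at $x_0$ and vanishing outside $B_r(x_0)$. Suppose that $\|W_r\|\leq Cr$ and
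$$G\big(\cL[x-y]+W_r(x)-W_r(y)\big)\geq c'|x-y|\qquad\mbox{for all }x,y,$$
with $C$ and $c'>0$ independent of $r$. Then $H+W_r$ satisfies (ii) and (iii) of Definition \ref{adm} for small $r$.
\end{lemme}

\noindent{\em Proof.} Condition (ii) is clear. Choose $\rho$ such that $H-\cL$ has Lipschitz constant at most $c'/4$ in $B_\rho(x_0)$. By (\ref{lipG}), condition (iii) holds with the constant $c'/2$ for pairs of points in that ball. If one point is in $B_r(x_0)$ and the other is outside $B_\rho(x_0)$, the left-hand side of (iii) is at least $c|x-y|-2Cr$, which exceeds $\frac c2|x-y|$ for small $r$. For all other pairs nothing has changed.
\fin

The proof now proceeds through four claims. The first makes $H$ look like a large multiple of $D^2P$, up to a constant, near $x_0$.

\medskip
\noindent{\bf Claim 1:} {\it There is a linear map $\cL_0:\R^N\to S$ with the following property. For every sufficiently large $\Lambda$ one can add to $u$ a smooth function, supported near $x_0$ and arbitrarily small in $C^2$, so that the pair remains admissible with the same $K$ and
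\begin{equation}\label{steer}
DH(x_0)=\Lambda T+\cL_0.
\end{equation}}

\noindent{\em Proof of Claim 1.} Call a linear map $\cL:\R^N\to S$ {\it good} if $G(\cL[e])>0$ for all $e\neq0$. By (iii), $DH(x)$ is good at every $x\in B\setminus\Sigma$.

Write a symmetric $3$-tensor $J$ as $J_1+J_2$, where $J_1$ contains the components with at least two indices among the variables $x'$, and $J_2$ those with at least two indices among the variables $x''$. Both parts are symmetric, and $J_1[e]''=0$, $J_2[e]'=0$. Let $J(x)=D^3u(x)$. Then
$$DH(x_0)=\cL_0+J_2(x_0),\qquad\mbox{where }\cL_0=J_1(x_0)-DK(x_0),\quad\cL_0[e]''=0.$$
Moreover $G(J_2(x)[e])\geq G(DH(x)[e])$, so $J_2(x)$ is good for every $x\in B\setminus\Sigma$.

The set $B\setminus\Sigma$ is connected. Let $\gamma$ be a path in it from $x_0$ to a point near $\partial B$, where $J=T$. We join $DH(x_0)$ to $\cL_0+\Lambda T$ by following in turn the three paths
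$$\cL_0+sJ_2(x_0)\ \ (1\leq s\leq\Lambda),\qquad\cL_0+\Lambda J_2(\gamma(s)),\qquad\cL_0+\Lambda(T_2+sT_1)\ \ (0\leq s\leq1).$$
The first consists of good maps, since
$$G\big((\cL_0+sJ_2(x_0))[e]\big)=s\,G(J_2(x_0)[e])-\theta\|\cL_0[e]\|$$
increases with $s$. The second does so for large $\Lambda$, by compactness of $\gamma$. So does the third, because $G((T_2+sT_1)[e])\geq G(T[e])\geq c_1|e|$. By compactness there is $c''>0$ such that $G(\cL[e])\geq c''|e|$ along the whole path.

Any two maps on the path differ by a symmetric tensor, that is, by $D^3q$ for a cubic form $q$. Fix $\chi\in C_c^\infty(B)$ equal to $1$ near $0$. Divide the path into finitely many pieces, so short that for each corresponding $q$ the map $D^2(\chi q)$ has Lipschitz constant at most $c''/4$. For the first piece, add $r^3(\chi q)((x-x_0)/r)$ to $u$. This adds to $H$ a map $W_r$ of size $O(r)$ with Lipschitz constant at most $c''/4$, so Lemma \ref{local} applies with $c'=c''/2$. For small $r$ the new pair is admissible, and $DH(x_0)$ has moved to the end of the first piece. Repeating this for the other pieces proves the claim.
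\fin

\noindent{\bf Claim 2:} {\it In Case I, $u$ can be approximated in $C^1(\overline B)$ by functions belonging to admissible pairs $(\tilde u,\tilde K)$ for which $\tilde u$ is smooth and $\tilde K=0$ near $x_0$.}

\medskip
\noindent{\em Proof of Claim 2.} Let $k$ be a Lipschitz constant for $K$ near $x_0$. Claim 1 does not change $K$, and $\cL_0$ does not depend on $\Lambda$. So we may assume that (\ref{steer}) holds with
$$c':=\Lambda c_1-2\max_{|e|=1}\|\cL_0[e]\|-4k>0.$$
For small $r$, take $\Phi$, $\zeta$ and $R$ from Lemma \ref{model}(a) with $Z_0=-K(x_0)/(\Lambda r)$. Writing $\hat x=(x-x_0)/r$, set
$$\tilde u(x)=u(x)+\Lambda r^3(\Phi-P)(\hat x),\qquad\tilde K(x)=(1-\zeta(\hat x))K(x).$$
Since $\cC$ is a cone, $\tilde K$ takes its values in $\cC$, and it vanishes near $x_0$. The difference $\tilde u-u$ is smooth and supported in $\overline{B_r(x_0)}$, and its gradient is $O(r)$. Furthermore $D^2\tilde u-\tilde K=H+W_r$, where
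$$W_r(x)=\Lambda r\,(R-D^2P)(\hat x)+E(x),\qquad E(x)=\zeta(\hat x)\big(K(x)-K(x_0)\big).$$
Thus $\|W_r\|\leq Cr$. Because $|\hat x||\nabla\zeta(\hat x)|\leq1$, the map $E$ has Lipschitz constant at most $2k$. As $rD^2P(\hat x)=T[x-x_0]$, we have
$$DH(x_0)[x-y]+W_r(x)-W_r(y)=\Lambda r\big(R(\hat x)-R(\hat y)\big)+\cL_0[x-y]+E(x)-E(y).$$
By (\ref{Rell}) and (\ref{lipG}), the value of $G$ on this matrix is at least $c'|x-y|$. Lemma \ref{local} shows that $(\tilde u,\tilde K)$ is admissible for small $r$.
\fin

\noindent{\bf Claim 3:} {\it The proposition holds in Case I.}

\medskip
\noindent{\em Proof of Claim 3.} By Claim 2 we may assume that $u$ is smooth and $K=0$ in a ball around $x_0$. Choose $\chi=\chi_1(x')\chi_2(x'')$ supported in this ball, with $\chi_1,\chi_2\geq0$ smooth and equal to $1$ near $x_0'$ and $x_0''$ respectively. Write $U_0=U(x'-x_0')$ and, for $s>0$, set
$$u_s=u+s\chi U_0,\qquad K_s=K+s\chi D^2U_0.$$
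Then $u_s\to u$ in $C^1(\overline B)$ as $s\to0$, and $K_s$ takes its values in $\cC$. We add the subspace $\{x'=x_0'\}$ to $\Sigma$. The two diagonal blocks of $D^2u_s-K_s-H$ are
$$s\chi_2\big(\nabla\chi_1\otimes\nabla U_0+\nabla U_0\otimes\nabla\chi_1+U_0D^2\chi_1\big)\qquad\mbox{and}\qquad s\chi_1U_0D^2\chi_2.$$
The first is smooth, since $\chi_1$ is constant near $x_0'$. The second is $C^1$. Both have $C^1$ norm $O(s)$, so by (\ref{lipG}) the pair $(u_s,K_s)$ is admissible for small $s$.

Near $x_0$ the function $u_s-sU_0$ is smooth. Now $\nabla U$ is nonzero and homogeneous of degree $1-\delta<\eps$, so $u_s\notin C^{1,\eps}(B')$. Likewise $D^2U$ is nonzero and homogeneous of degree $-\delta$ on $\R^5$, with $\delta(5+\eps)\geq5$, so $u_s\notin W^{2,5+\eps}(B')$.
\fin

\noindent{\bf Claim 4:} {\it The proposition holds in Case II.}

\medskip
\noindent{\em Proof of Claim 4.} Here $K=0$ and $\cL_0=0$. By Claim 1 we may assume that $DH(x_0)=\Lambda T$. With $\Phi$ from Lemma \ref{model}(b), set
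$$u_r(x)=u(x)+\Lambda r^3(\Phi-P)\Big(\frac{x-x_0}r\Big),$$
and add the point $x_0$ to $\Sigma$. Then $u_r-u$ is $O(r)$ in $W^{2,\infty}(B)$, and $u_r$ is not twice differentiable at $x_0$. By (\ref{Rell}), Lemma \ref{local} applies with $c'=\Lambda c_1$, so $(u_r,0)$ is admissible for small $r$.

This completes the proof of Proposition \ref{dense}, and with it the proofs of Theorems \ref{th1} and \ref{th2}.
\fin

\end{document}
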